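\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\Dt}{\partial_t+v\cdot\nabla_x}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\title[Non-uniqueness for Maxwell molecules]{Non-uniqueness for the Boltzmann equation with Maxwell molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

In this note we show that the solutions of the Boltzmann equation provided by the theory of DiPerna and Lions \cite{DL1,DL2} are not determined by their initial values, even when the collision kernel is constant. Uniqueness in that theory is a long-standing question, see \cite[\S2]{Si}. It was recently answered in the negative for hard spheres \cite{O1,O2}, by a construction which uses the vanishing of that kernel at zero relative velocity.

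The equation, for $(x,v)\in\R^3\times\R^3$, is
\begin{equation}\label{eq:B}
(\Dt)f=Q^+(f,f)-\nu[f]f,\qquad f|_{t=0}=f_0\ge0,
\end{equation}
where
\begin{gather*}
Q^+(f,g)=\iint B\,f(v')g(v_*')\,d\sigma\,dv_*,\qquad \nu[f]=\iint B\,f(v_*)\,d\sigma\,dv_*,\\
v',v_*'=\tfrac12(v+v_*)\pm\tfrac12|v-v_*|\sigma,\qquad \sigma\in S^2 .
\end{gather*}
Here $B=B(|v-v_*|,\cos\theta)$, and $\theta$ is the angle between $\sigma$ and $v-v_*$. We put $\rho[f]=\int f\,dv$ and $Q(f,f)=Q^+(f,f)-\nu[f]f$.

A \emph{solution} on $[0,T]$ is a non-negative $f\in C([0,T];L^1(\R^6))$ such that $Q^+(f,f)$ and $\nu[f]f$ lie in $L^\infty((0,T);L^1)$ and \eqref{eq:B} holds in the sense of distributions. We call it \emph{admissible} if $(1+|x|^2+|v|^3+|\log f|)f$ is bounded in $L^1$, the local conservation laws of mass, momentum and energy hold, and
\begin{equation}\label{eq:H}
\int f(t)\log f(t)+\int_0^t\mathcal D(f)\le\int f_0\log f_0,\quad
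\mathcal D(f)=\frac14\int B\,(f'f_*'-ff_*)\log\frac{f'f_*'}{ff_*}.
\end{equation}
Admissible solutions are renormalized solutions, and by \cite{DL1,DL2} they continue as such for all times.

The model case is that of Maxwell molecules with isotropic scattering.

\begin{thm}\label{t1}
Let $B$ be a positive constant. Then two different admissible solutions of \eqref{eq:B} start from one compactly supported $f_0$ of finite mass, energy and entropy.
\end{thm}

For this kernel $\nu[f]$ is a multiple of $\rho[f]$, and the spatially homogeneous equation is an ordinary differential equation in $L^1$, with unique solutions \cite{Mo}. In particular there is no analogue of Wennberg's solutions with increasing energy \cite{We}. In the inhomogeneous case uniqueness is known under Maxwellian upper bounds \cite{KS}, and when one of the solutions is a strong one \cite{Li}. Chen and Holmer \cite{CH} showed that the solution map need not be uniformly continuous in Sobolev spaces of low order, and small self-similar solutions with singular data were found in \cite{NYY}.

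The proof applies to all kernels such that
\begin{equation}\label{eq:hyp}
B\ge0\text{ is bounded and continuous on }[0,\infty)\times[-1,1],\qquad b:=B(0,\cdot)>0 .
\end{equation}
These include cutoff Maxwell molecules with a continuous positive angular factor, and the mollified soft potentials $(1+|v-v_*|)^{\gamma}b(\cos\theta)$, $\gamma<0$. Theorem \ref{t1} is a special case of

\begin{thm}\label{t2}
Assume \eqref{eq:hyp}. There is a constant $C$ such that for every $\epsilon>0$ one can find $f_0\ge0$ with the following properties. It is smooth outside the origin of $\R^6$, it is supported in the ball of radius $\epsilon$, and $\|f_0\|_{L^1}+\|f_0\|_{L^{3/2}}<\epsilon$. For arbitrarily small $T>0$, the problem \eqref{eq:B} has two different admissible solutions on $[0,T]$, and both satisfy
\begin{equation}\label{eq:rho}
\rho[f](t,x)\le C/t .
\end{equation}
\end{thm}

The bound \eqref{eq:rho} is the borderline one. A variant of the weak-strong uniqueness argument of Lions \cite{Li} gives

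\begin{thm}\label{t3}
Let $A=\sup\int B\,d\sigma<\infty$. Suppose that a solution $f$ satisfies $\rho[f]\le\epsilon/t+\gamma(t)$, with $\gamma\in L^1(0,T)$ and $4A\epsilon<1$. Then no other solution has the same initial value.
\end{thm}

The general plan of the proof of Theorem \ref{t2} is that of \cite{O1}. The datum consists of nearly monokinetic streams, interleaved in thin layers, at a geometric sequence of scales. An unseeded family of approximate solutions is compared with a seeded one, tuned to touch a prescribed bound. A dilation leads to a linear branching equation, and a submersion argument for iterated collisions shows that its solution is not zero.

In \cite{O1,O2} a narrow velocity distribution hardly collides with itself. Under \eqref{eq:hyp} it does so at a rate proportional to its density, however narrow it is, and this calls for a different construction. Our streams are clouds in local equilibrium which expand in all three directions. Their speeds tend to zero with their sizes, so that infinitely many of them can disperse without meeting (\S\ref{s3}). Collisions at small relative velocity then become the source of the amplification: one slow particle in a cloud has exponentially many descendants, and a second cloud throws some of these to the next scale (\S\ref{s42}). That process is not irreducible, and we compensate by a spectral choice of the growth exponent (\S\ref{s43}).

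We do not treat kernels which are unbounded at zero relative velocity or at grazing angles, and our data are not bounded.

\section{Review of the collision operator}

We may assume that $B$ is even in $\cos\theta$, so that $Q^+$ is symmetric. Multiplying $f$ by a constant we may also assume that $\int b\,d\sigma=1$.

When velocities $u$ and $w$ collide, the outgoing velocities lie on the sphere with diameter $[u,w]$, that is, $(v-u)\cdot(v-w)=0$. The coarea formula gives Carleman's representation \cite{Ca}: $Q^+(f,g)=\int f(u)Q^+(\delta_u,g)\,du$, where
\begin{equation}\label{eq:car}
Q^+(\delta_u,g)(v)=\frac4{|v-u|}\int_{(w-v)\perp(v-u)}\frac{B\,g(w)}{|w-u|}\,dS(w).
\end{equation}
On the plane of integration,
\begin{equation}\label{eq:pyth}
|w-u|^2=|v-u|^2+|w-v|^2 .
\end{equation}
For upper bounds we replace $B$ by a constant, and are then free to translate and dilate in $v$. We recall that $Q(M,M)=0$ for every Maxwellian $M$. Throughout,
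\[ q=20,\qquad \alpha=4/3 .\]

\begin{lem}\label{l:Q}
We have
\begin{align}
Q^+(\delta_u,\langle\cdot\rangle^{-q})(v)&\le C(1+|v-u|^{-1})\langle v\rangle^{-q}&&\text{for $u$ in a bounded set},\label{eq:Qa}\\
Q^+(\delta_u,|\cdot|^{-\alpha})(v)&\le C|v-u|^{-\alpha}&&\text{for all }u,\label{eq:Qb}\\
Q^+(\langle\cdot\rangle^{-q},\langle\cdot\rangle^{-q})(v)&\le C\langle v\rangle^{-q}.\label{eq:Qc}
\end{align}
\end{lem}

\begin{proof}
Put $e=|v-u|$. In \eqref{eq:Qa} we replace $\langle w\rangle$ by $\langle w-u\rangle$. By \eqref{eq:pyth} the integral in \eqref{eq:car} is then at most $C\int_e^\infty\langle r\rangle^{-q}dr\le C\langle e\rangle^{1-q}$. In \eqref{eq:Qb} it is at most $C\int_{\R^2}|z|^{-\alpha}(e^2+|z|^2)^{-1/2}dz=Ce^{1-\alpha}$, by rearrangement. In \eqref{eq:Qc} one of the incoming velocities, say $w$, has $|w|\ge|v|/\sqrt2$, so that $\langle w\rangle^{-q}\le C\langle v\rangle^{\alpha-q}|w|^{-\alpha}$. Now apply \eqref{eq:Qb}.
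\end{proof}

We will use the dilations $D_\mu(t,x,v)=(\mu^2t,\mu^3x,\mu v)$ and the invariant weight
\[
W=\bigl(1+t^{-1/2}(|x|^{1/3}+|v|)\bigr)^{-q}=(t^{1/2}/\ell)^q(1+|v|/\ell)^{-q},\qquad \ell=t^{1/2}+|x|^{1/3}.
\]
We write $\|h(t)\|=\operatorname{ess\,sup}_{x,v}|h|/W$. Since $(t|v|)^{1/3}\le t^{1/2}+|v|$,
\begin{equation}\label{eq:W}
W(t',x-(t-t')v,v)\le2^qW(t,x,v),\qquad 0<t'\le t .
\end{equation}
Also $\rho[W]\le Ct^{q/2}\ell^{3-q}\le Ct^{3/2}$ and $\int W\,dx\,dv=Ct^6$. As $q>18$, the function $(|x|^2+|v|^3)W$ is integrable as well.

\section{Cold clouds and their perturbations}\label{s3}

\subsection{The initial datum}

Let $R=\sqrt{21}$, $y_\pm=(1,\pm R,0)$ and $U_\pm=(0,\mp2R,0)$. The two lines
\[ x_\pm(t)=(1+t)y_\pm+tU_\pm=(1+t,\pm R(1-t),0) \]
cross at $t=1$. Choose smooth functions $\zeta$ on $\R^3$ and $\psi$ on $\R$, with values in $[0,1]$. We take $\zeta$ supported in the unit ball and equal to $1$ on the ball of radius $1/2$. We take $\psi\not\equiv0$ of period $1$ and supported in $\Z+[-\frac18,\frac18]$. For $0<\omega\le a\le1/100$ put
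\[
\chi_\pm(Y)=a^{-1}\zeta\bigl((Y-y_\pm)/a\bigr)\,\psi\bigl(Y_3/\omega\pm\tfrac14\bigr),\qquad \kappa=\omega/20 .
\]
The parameters $a,\omega$ will be fixed in Lemma \ref{l:grow}. Except in the proof of that lemma, constants may depend on them.

A \emph{cloud} is an index $j=(k,\pm)$, $k\in\Z$. To it we attach $\mu=2^{-k}$, $\tau=\mu^2$, and the coordinates
\[
s=\frac t{t+\tau},\qquad Y=\frac{x-\mu tU_\pm}{\mu(t+\tau)},\qquad \eta=\frac{(t+\tau)v-x}{\mu^3}-U_\pm .
\]
This is a rescaled form of Nikol'skii's transformation \cite{Ni}. Along free flights $\eta$ is constant and $dY/ds=\eta$. Moreover $dx\,dv=\mu^{12}dY\,d\eta$, and
\[
v=u_j+\lambda_j\eta,\qquad u_j=\frac{x+\mu^3U_\pm}{t+\tau},\qquad \lambda_j=\frac{\mu^3}{t+\tau}.
\]
Two rates will appear:
\[
r_j=\mu^{-5}\lambda_j^3=\frac{\tau^2}{(t+\tau)^3},\qquad \beta_j=\frac{r_j(t+\tau)^{1/2}}{\lambda_j}=\frac{\mu}{(t+\tau)^{3/2}}.
\]
They satisfy
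\begin{equation}\label{eq:rates}
r_j\le\beta_j\le\min(t^{-1},\mu^{-2}),\quad \mu\beta_j\le t^{-1/2},\quad \int_0^\infty\beta_j\,dt=2,\quad\int_0^tr_j\le s .
\end{equation}

Define
\[
\Omega_j=\{(t,x):\dist(Y,\supp\chi_\pm)\le\kappa(1+s)\},\qquad S_j=\{(t,x)\in\Omega_j,\ |\eta|\le\kappa\}.
\]
The set $S_j$ is invariant under forward free flight. The $\Omega_j$ are disjoint. Indeed, different values of $k$ are separated by $x_1=\mu(t+\tau)Y_1$, where $|Y_1-1|\le2a$. The two clouds with the same $k$ share the coordinate $Y_3$ and occupy different layers. On $\Omega_j$ we have
\begin{equation}\label{eq:onO}
\ell\asymp(t+\tau)^{1/2},\qquad |u_j|+\lambda_j\le C\ell,\qquad W\asymp s^{q/2}\ \text{ for }|\eta|\le1 .
\end{equation}

Let $M_k(\eta)=(4\pi\tau^2)^{-3/2}e^{-|\eta|^2/4\tau^2}$ and $G_k(\eta)=(2\pi\tau^2)^{-3/2}e^{-|\eta|^2/2\tau^2}\zeta(\eta/\mu)$. With $k_0$ large, in particular $2^{-k_0}\le\kappa/4$, we put
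\[
F=\sum_{k\ge k_0,\,\pm}\mu^{-5}\chi_\pm(Y)G_k(\eta),\qquad f_0=F|_{t=0},\qquad S=\bigcup_{k\ge k_0,\,\pm}S_j .
\]
The term $j$ has mass $O(\mu^7)$ and supremum $O(\mu^{-11})$. At $t=0$ it is supported where $|x|\asymp\mu^3$ and $|v|\le C\mu$. So $f_0$ has the smoothness, support and size required in Theorem \ref{t2}, once $k_0$ is large.

\subsection{Splitting the equation}

We look for $f=g+d+h$, with a cold part $g$ and a slow part $d$, both supported in $S$, and a hot part $h$:
\begin{equation}\label{eq:sys}
\begin{split}
(\Dt+\nu[f])g&=\1_SQ^+(g,g),\\
(\Dt+\nu[f])d&=2\cdot\1_SQ^+(g,d+h),\\
(\Dt+\nu[f])h&=\1_{S^c}Q^+(g,g+2d+2h)+Q^+(d+h,d+h).
\end{split}
\end{equation}
The sum of these equations is \eqref{eq:B}. We start at a time $t_0>0$, with $g=F$, $d=0$ and $h=h_0\ge0$, $\|h_0\|<\infty$. The three parts are measured against the weights
\[
M=\sum_{k\ge k_0,\,\pm}\mu^{-5}M_k(\eta)\1_{S_j},\qquad P=\sum_{k\ge k_0,\,\pm}s^{q/2}|\eta|^{-\alpha}\1_{S_j},\qquad W .
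\]

\begin{lem}\label{l:bil}
On $\Omega_j$ we have $\rho[M]\le r_j$ and
\begin{gather}
Q^+(M,M)\le Cr_j\mu^{-5}M_k\1_{|\eta|\le2\kappa},\qquad Q^+(M,P)\le Cr_js^{q/2}|\eta|^{-\alpha},\label{eq:b1}\\
Q^+(M,W)\le C\beta_j(1+|\eta|^{-1})W,\label{eq:b2}\\
Q^+(M,P)\le C\mu r_jW\quad\text{for }|\eta|>\kappa .\label{eq:b3}
\end{gather}
Everywhere,
\begin{equation}\label{eq:b4}
\rho[P+W]\le Ct^{3/2},\qquad Q^+(P+W,P+W)\le Ct^{3/2}W .
\end{equation}
\end{lem}

\begin{proof}
We have $M_k*|\cdot|^{-\gamma}\le C|\eta|^{-\gamma}$ for $\gamma=1,\alpha$. Hence \eqref{eq:b1} follows from $Q(M_k,M_k)=0$ and \eqref{eq:Qb}. The estimate \eqref{eq:b2} follows from \eqref{eq:Qa}, dilated by $\ell$, and \eqref{eq:onO}.

In \eqref{eq:b3} only $|\eta|\le2\kappa$ occurs, so $W\asymp s^{q/2}$. Let $\eta'$ and $w$ be the incoming values of $\eta$ in $M$ and in $P$. Since $M_k\le C\mu$ for $|\eta'|>\mu$, that range is handled by \eqref{eq:Qb}. If $|\eta'|\le\mu$ and $|w|\le\kappa<|\eta|$, then \eqref{eq:pyth} gives $|w|\ge\kappa/2$ and $|w-\eta|^2\le4\kappa\mu$. So in \eqref{eq:car} we integrate a bounded function over an area $O(\mu)$.

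For \eqref{eq:b4} note that $s^{q/2}\ell^3\le Ct^{3/2}$ on $\Omega_j$. This bounds $\rho[P]$. By \eqref{eq:Qa}, $Q^+(P,W)\le Cs^{q/2}(\lambda_j^3+\ell\lambda_j^2)W$. By \eqref{eq:Qb} and $2\alpha<3$, $Q^+(P,P)\le Cs^q\lambda_j^3\1_{|\eta|\le2\kappa}$. Finally $Q^+(W,W)\le C\rho[W]W$ by \eqref{eq:Qc}.
\end{proof}

For $t_0\le t\le1$ these estimates show that all the collision terms in \eqref{eq:sys} are bounded bilinear maps for the norm $\sup|g|/M+\sup|d|/P+\sup|h|/W$. Free transport is bounded for this norm too. Picard iteration, with the integrating factor $\exp(-\int\nu[f])$, therefore gives a unique non-negative solution. It depends continuously on $h_0$, and it exists for as long as the norm stays bounded. We write $|h|_t=\sup_{t_0\le t'\le t}\|h(t')\|$.

\begin{prop}\label{p:ap}
There are $N\ge4$ and $0<T_0\le1$ such that the following holds for all large $k_0$, with constants independent of $t_0$ and $k_0$. If $t\le T_0$ and $|h|_t\le2$, then $g\le CM$, $d\le C|h|_tP$, and
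\begin{equation}\label{eq:h}
\begin{gathered}
(\Dt+\nu[F])h=Kh+\mathcal E,\qquad Kh=2\cdot\1_{S^c}Q^+(F,h),\\
\|\mathcal E(t)\|\le C(t^{-1/2}|h|_t+t^N).
\end{gathered}
\end{equation}
If $h_0=0$, the solution exists on $[t_0,T_0]$ and $|h|_t\le t^N$.
\end{prop}

\begin{proof}
Let $e_j(t)$ and $p_j(t)$ be the suprema of $|g-F|/M$ and of $d/P$ over $S_j$, up to time $t$. Assume for the moment that all $e_j\le1$, so that $g\le CM$. By \eqref{eq:b1} and \eqref{eq:b2},
\[ p_j(t)\le C\int_{t_0}^t(r_jp_j+\beta_j|h|_{t'})\,dt' .\]
Hence $p_j\le C|h|_t$ by \eqref{eq:rates}.

Next, $|\eta|G_k\le C\tau M_k$, and $G_k$ differs from a Maxwellian by at most $C\tau M_k$. So on $S_j$,
\[
|(\Dt)F|\le C\tau\,\frac{ds}{dt}\,M,\qquad |Q(F,F)|\le C\tau r_jM .
\]
Since $M_k(\eta)$ is constant along free flights and $\nu[d+h]\le Ct^{3/2}$, we get $e_j\le C\tau+C\int_{t_0}^t(r_je_j+t'^{3/2})\,dt'$. Thus
\begin{equation}\label{eq:e}
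e_j(t)\le C(\tau+t^{5/2}).
\end{equation}
This is at most $1/2$ when $k_0$ is large and $T_0$ is small, and a continuity argument removes the assumption.

Now let $L_i(t)$ be the supremum of $g/M$ over $S_j\cap\{|\eta|>2^{i/2}\mu\}$. Initially $g$ vanishes for $|\eta|>\mu$. An outgoing $|\eta|>2^{(i+1)/2}\mu$ requires an incoming $|\eta|>2^{i/2}\mu$. Hence $L_{i+1}\le C\int_{t_0}^tr_jL_i$, and $L_i\le C^{i+1}s^i$. Given an integer $N$, take $i=N+q/2$, and $k_0$ so large that $2^{(i+1)/2}\mu\le\kappa$. For $|\eta|>\kappa$ we obtain
\[
Q^+(g,g)\le C^{i+2}s^{i}r_j\mu^{-5}M_k\1_{|\eta|\le2\kappa}\le t^NW .
\]
The last inequality holds for large $k_0$, because $s^N\le t^N\tau^{-N}$ and $e^{-\kappa^2/4\tau^2}$ decays faster than any power of $\tau$.

The other terms in $\mathcal E$ are
\[
(\nu[F]-\nu[f])h,\quad 2\cdot\1_{S^c}Q^+(g-F,h),\quad 2\cdot\1_{S^c}Q^+(g,d),\quad Q^+(d+h,d+h).
\]
By Lemma \ref{l:bil}, \eqref{eq:e} and \eqref{eq:rates}, each is at most $Ct^{-1/2}|h|_tW$ in absolute value. This proves \eqref{eq:h}, with $C$ independent of $N$.

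We also have $\|Kh\|\le C\|h\|/t$. So if $h_0=0$, then \eqref{eq:W} gives
\[ |h|_t\le C_1\int_{t_0}^t\bigl(|h|_{t'}/t'+t'^N\bigr)\,dt', \]
with $C_1\ge1$ independent of $N$. Fix $N\ge4C_1$. Gronwall's inequality yields $|h|_t\le t^N$, and the solution continues up to $T_0$.
\end{proof}

\section{The linear equation at small scales}

Composition with $D_{2^{-l}}$ turns the linear part of \eqref{eq:h} into
\begin{equation}\label{eq:lin}
(\Dt+\nu_l)H=K_lH,
\end{equation}
where
\[
K_lH=2\sum_{k\ge k_0-l,\,\pm}r_j\chi_\pm(Y)\1_{|\eta|>\kappa}\int Q_l^+(\delta_{u_j+\lambda_j\eta'},H)\,G_{k+l}(\eta')\,d\eta' ,
\]
and $Q_l^+$ has the kernel $B(2^{-l}|v-v_*|,\cos\theta)$. We also allow $l=\infty$. The kernel is then $b$, $G_{k+l}$ is replaced by $\delta_0$, and the sum is over all $k\in\Z$. The functions $\nu_l\ge0$ converge to $\nu_\infty=\sum r_j\chi_\pm(Y)$, locally uniformly in $t>0$. The equation with $l=\infty$ is invariant under $D_2$.

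By \eqref{eq:Qa} we have $|K_lH|\le C\beta_j\|H\|W$ on $\Omega_j$, for all $l\le\infty$. On an interval $I=[t_-,t_+]\subset(0,\infty)$ put
\[
\T_lH(t,x,v)=\int_{t_-}^te^{-\int_{t'}^t\nu_l}\,(K_lH)(t',x-(t-t')v,v)\,dt',
\]
where $\nu_l$ is integrated along the flight. For the norm $\sup_I\|H(t)\|$ we have
\begin{equation}\label{eq:vol}
\|\T_l^i\|\le(C\log(t_+/t_-))^i/i!.
\end{equation}
In particular the initial value problem for \eqref{eq:lin} has a unique solution, given by the Neumann series.

\subsection{Compactness}

\begin{lem}\label{l:comp}
Let $l_n\to\infty$, the value $l_n=\infty$ being allowed. Suppose that $|H_n|\le W$ for $t\in I$ and that $H_n\to0$ weak-$*$. Then $\sup_I\|\T_{l_n}^3H_n(t)\|\to0$.
\end{lem}

\begin{proof}
We first truncate $K_l$, changing $\T_l$ by an operator of arbitrarily small norm, uniformly in $l$. As $\beta_j\to0$ on $I$ when $|k|\to\infty$, we may keep finitely many clouds. A flight spends a time $O(1/|v|)$ in these, so we may insert a smooth compactly supported cutoff in $v$. We may then do the same in the variable $w$ of \eqref{eq:car}.

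Choose Borel representatives with $|H_n|\le W$ everywhere. The truncated $\T_{l_n}^3H_n$ vanish outside a fixed bounded set, on which $W$ is bounded below. So it suffices to show that their values at $z_n$ tend to zero whenever $z_n\to z=(t,x,v)$.

Such a value is a finite sum, over triples of clouds $j_1,j_2,j_3$, of averages in $\eta_1',\eta_2',\eta_3'$ of integrals
\begin{equation}\label{eq:chain}
\int a_n(\xi)H_n(\Psi_n(\xi))\,d\xi .
\end{equation}
The supports of the $G_{k+l_n}$ shrink to $0$, so we may fix values $\eta'_{i}$ which tend to $0$ as $n\to\infty$. In the limit, $\xi=(t_1,w_1,t_2,w_2,t_3,w_3)$ runs over the nine-dimensional manifold given by $t>t_1>t_2>t_3$ and
\begin{gather*}
w_0=v,\qquad x_1=x-(t-t_1)v,\qquad x_{i+1}=x_i-(t_i-t_{i+1})w_i,\\
(w_i-w_{i-1})\cdot n_i=0,\qquad n_i:=w_{i-1}-u_{j_i}(t_i,x_i),
\end{gather*}
and $\Psi(\xi)=(t_3,x_3,w_3)\in\R^7$. The factors $\1_{|\eta|>\kappa}$ keep the $n_i$ away from zero. In local coordinates $\Psi_n\to\Psi$ in $C^1$, and the $a_n$ are bounded, with uniformly bounded supports.

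Along a subsequence the $a_n$ converge almost everywhere. Indeed, the first factor $\1_{|\eta|>\kappa}$ depends only on $z_n$, the other two are discontinuous on null sets, and the remaining factors converge uniformly.

We claim that $\Psi$ is a submersion almost everywhere. Fix $t_1$, and consider first the map $(w_1,t_2,w_2,t_3)\mapsto(t_3,x_3)$. Varying $w_2$ alone moves $x_3$ in all directions orthogonal to $n_2$. Now vary $w_1$ in its plane, keeping the times fixed. Then $\delta n_2=\gamma\,\delta w_1$ with a scalar $\gamma>0$, and the constraint on $w_2$ gives
\[
\delta x_3\cdot n_2=-\delta w_1\cdot\bigl((t_1-t_3)n_2-\gamma(t_2-t_3)(w_2-w_1)\bigr).
\]
This vanishes for all $\delta w_1\perp n_1$ only if $w_2$ lies on a certain line. So the map has rank $4$ almost everywhere, and there its differential has a two-dimensional kernel.

A vector in this kernel with $\delta w_2=0$ satisfies $(t_1-t_2)\delta w_1=(w_1-w_2)\delta t_2$, and such vectors span at most a line. Choose a vector in the kernel with $\delta w_2\ne0$. For it $\delta n_3=\delta w_2$, and the constraint on $w_3$ gives
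\[ \delta w_3\cdot n_3=\delta w_2\cdot(n_3-w_3+w_2). \]
As $w_3$ varies, $n_3-w_3+w_2$ fills an affine plane which avoids the origin. So $\delta w_3\cdot n_3\ne0$ for almost every $w_3$. Varying $w_3$ alone gives the directions orthogonal to $n_3$, and the claim follows.

Up to an arbitrarily small error in $L^1$, we may now replace $a_n$ by a finite sum of fixed continuous functions, each supported in a chart in which $\Psi$ is a projection. Their push-forwards by $\Psi_n$ have densities which converge in $L^1(\R^7)$. Since $H_n\to0$ weak-$*$, the integral \eqref{eq:chain} tends to zero.
\end{proof}

\begin{lem}\label{l:lim}
Let $p>0$ and $l_n\to\infty$. Let $H_n$ solve \eqref{eq:lin} with $l=l_n$, up to an error $\mathcal E_n$, on intervals $J_n$. Suppose that $\|H_n(t)\|\le t^p$, and that $\|\mathcal E_n(t)\|\to0$ locally uniformly in $t>0$. Then every weak-$*$ limit of $H_n$ solves \eqref{eq:lin} with $l=\infty$. If $\inf J_n\to0$ and the limit is zero, then $\|H_n(t)\|\to0$ uniformly for $t\in J_n$ in compact subsets of $(0,\infty)$.
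\end{lem}

\begin{proof}
For a test function $\phi$, the transposes ${}^tK_l\phi$ are bounded, have bounded support in $(t,x)$, and converge almost everywhere to ${}^tK_\infty\phi$. As $W$ is integrable, this gives the first statement.

For the second, work on $[t_-,t_+]$ with $t_-$ small. There $H_n=H_n^0+\T_{l_n}H_n$, where $\|H_n^0\|\le Ct_-^p+o(1)$. Iterating three times and using \eqref{eq:vol} and Lemma \ref{l:comp}, we find
\[ \limsup_n\ \sup_{t_-\le t\le t_+}\|H_n(t)\|\le Ct_-^p\bigl(1+\log(t_+/t_-)\bigr)^2 .\]
Let $t_-\to0$.
\end{proof}

\subsection{Growth}\label{s42}

\begin{lem}\label{l:grow}
One can choose $a$, $\omega$ and a compact set $E\subset\R^6$ so that the solution of \eqref{eq:lin} with $l=\infty$ and $H(3/4)=\1_E$ has $\sup_{t\ge1}t^{-2}\|H(t)\|=\infty$.
\end{lem}

\begin{proof}
The Neumann series for $H$ is the expected density of the following branching process. A particle flies freely. In the cloud $j$ it is replaced, at the rate $r_j\chi_\pm$, by two particles. The velocity of each has the law $b\,d\sigma$ on the sphere with diameter $[u_j,v]$. New particles with $|\eta|\le\kappa$ are discarded.

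Put $\bar v=(26/5,2R/5,0)$, and use the coordinates of the cloud $(0,+)$. Let $E$ consist of the $(x,v)$ such that, at time $3/4$,
\begin{gather*}
|v-\bar v/2|\le1/10,\qquad|\eta_3|\ge a^3,\\
|x+(t-\tfrac34)v-x_+(t)|\le a/8\quad\text{for some }t\in[0.85,0.9].
\end{gather*}
This is a compact set of positive measure. Let $E'=\{(8x,2v):(x,v)\in E\}$. For a particle starting from $z\in E$ at time $3/4$, let $\Gamma_\omega(z)$ be the expected number of its descendants in $E'$ at time $3$.

It is enough to arrange that $\Gamma_\omega\ge4^9$ on $E$. Indeed, by the invariance under $D_2$ the mass of $H$ at time $\frac34 4^m$ is then at least $4^{9m}|E|$, whereas $t^2W$ has mass $Ct^8$.

We first consider the averaged process, in which $\psi$ is replaced by its mean and nothing is discarded. In the next three steps $c,C>0$ are independent of $a$, and $a$ is small.

\emph{Entry.} Until time $0.95$ the initial particle can meet only the clouds with $k=0$. They lie in the slab $|x_1-1-t|\le Ca$, which the particle crosses with relative speed at least $1$. So the integral of the collision rate along its path is at most $C$. It spends a time at least $ca$ in $|Y-y_+|\le a/8$, where the rate is at least $c/a$. Its first collision therefore takes place there, with the cloud $(0,+)$, with probability at least $c$. The outgoing sphere passes through $\eta=0$ and has radius comparable to $1$. Hence, with probability at least $ca^2$, a particle with $|\eta|\le a/8$ is produced.

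\emph{Multiplication.} Collisions with the cloud $(0,+)$ do not increase $|\eta|$. So, as long as they collide with no other cloud, the descendants of this particle stay in $|Y-y_+|\le a/4$, and they branch at a rate at least $c/a$. The cloud $(0,-)$ reaches them only when $|t-1|\le Ca$, and avoiding it costs a factor $e^{-C}$. At $t=1$ the expected number of such descendants is thus at least $ce^{c/a}$.

\emph{Ejection.} With probability at least $c$, each of them has its next collision with the cloud $(0,-)$, at a time $\hat t\in[1,1+ca]$ and a point $\hat x=(2,0,0)+O(a)$. The outgoing sphere is within $O(a)$ of the sphere with centre $(1,0,0)$ and radius $R$. The centre of the cloud $(-1,+)$ moves along $8x_+(t/4)$, and the velocity which meets it at time $t$ is
\[
v(t)=\frac{8x_+(t/4)-\hat x}{t-\hat t}=(1,0,0)+\Bigl(\frac{7+t}{t-1},\frac{R(8-2t)}{t-1},0\Bigr)+O(a).
\]
The length of the vector in the large brackets is strictly decreasing on $(1,4)$. At $t=7/2$ it equals $R$, and $v(7/2)=\bar v+O(a)$. So $v(t)$ lies on the outgoing sphere for some $t$ which tends to $7/2$ as $a\to0$.

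Take the cap of radius $ca$ around this point. Remove from it the velocities with $|\eta_3|\le a^3$, in the coordinates of the cloud $(-1,+)$. These lie in a slab of width $O(a^3)$, so an area at least $ca^2$ remains. The remaining velocities lead to the interior of $E'$ at time $3$. The corresponding flights leave the slab $|x_1-1-t|\le Ca$ in a time $O(a)$. They stay behind the clouds with $k=-1$, for which $x_1=(8+2t)(1+O(a))$, until time $3$. So they are free of collisions with probability at least $c$.

Altogether, the averaged process yields at least $ca^4e^{c/a}$ particles in the interior of $E'$, for every $z\in E$, through histories which meet only the clouds with $k=0$. Fix $a$ so that this number exceeds $4^9$.

Now let $\omega\to0$ and $z_\omega\to z\in E$. Expand the contribution of those histories to $\Gamma_\omega(z_\omega)$ according to the ancestral collisions: their clouds, their times and their vectors $\sigma$. In our coordinates the two clouds have the constant velocities $0$ and $U_--U_+$, both with vanishing third component. So the successive values of $\eta$ do not depend on the collision times. For almost all choices of the $\sigma$'s they all have $\eta_3\neq0$, the first one by the definition of $E$.

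For such a choice nothing is discarded when $\omega$ is small, and the integral of $\nu_\infty$ along each flight converges to its averaged value. The heights $Y_3$ at the collisions are affine functions of the collision times, measured in $s$, with an invertible triangular matrix. By the Riemann--Lebesgue lemma the product of the factors $\psi$ converges weakly, as a function of these times, to the product of the means. Fatou's lemma, for the $\sigma$'s and for the sum over histories, shows that $\liminf\Gamma_\omega(z_\omega)\ge ca^4e^{c/a}$. Since $E$ is compact, $\Gamma_\omega\ge4^9$ on $E$ for small $\omega$.
\end{proof}

From now on $a$, $\omega$ and $E$ are fixed.

\subsection{Choice of the exponent}\label{s43}

\begin{lem}\label{l:p}
There is $p\in(1,2)$ such that the only solution of \eqref{eq:lin} with $l=\infty$ which satisfies $\|H(t)\|\le t^p$ for all $t>0$ is $H=0$.
\end{lem}

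\begin{proof}
Let $X$ be the space of complex functions on $\R^6$ bounded by a multiple of $W|_{t=1}$. Let $\mathcal S:X\to X$ send $H|_{t=1}$ to $(H\circ D_2)|_{t=1}$, where $H$ is a solution. Then $\mathcal S^m$ sends it to $(H\circ D_{2^m})|_{t=1}$. On $[1,4^m]$,
\[ H=H^0+\T_\infty H^0+\T_\infty^2H^0+\T_\infty^3H, \]
where $H^0$ is the damped free transport of $H|_{t=1}$. By \eqref{eq:W} and \eqref{eq:vol}, the first three terms define an operator of norm $O(m^2)$. The last term defines a compact operator, by Lemma \ref{l:comp} applied to weak-$*$ convergent subsequences of solutions.

So the essential spectral radius of $\mathcal S$ is at most $1$, and its spectrum outside the closed unit disc is discrete. Choose $p\in(1,2)$ so that the circle $|z|=4^p$ does not meet the spectrum.

If $\|H(t)\|\le t^p$, then $\phi_m=(H\circ D_{2^m})|_{t=1}$ satisfy $\phi_{m+1}=\mathcal S\phi_m$ and $\|\phi_m\|\le4^{pm}$ for all $m\in\Z$. Split $X$ by the Riesz projection of that circle. The inner component of $\phi_0$ is $\mathcal S^m$ applied to that of $\phi_{-m}$. The outer one is $\mathcal S^{-m}$ applied to that of $\phi_m$. Both tend to zero as $m\to\infty$. The same argument applies to every $\phi_m$, so $H=0$.
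\end{proof}

\section{Proof of Theorem \ref{t2}}

Take $p$ from Lemma \ref{l:p}, and $N$, $T_0$, $k_0$ from Proposition \ref{p:ap}. Put $t_n=\frac34 4^{-n}$.

\subsection{Limits of approximate solutions}

\begin{lem}\label{l:sol}
Let $T\le T_0$. Let $f_n$ come from solutions of \eqref{eq:sys} on $[t_n,T]$, with $t_0=t_n$ and $\|h_n(t)\|\le t^p$. Then a subsequence converges weakly to an admissible solution on $[0,T]$, which has the initial value $f_0$ and satisfies \eqref{eq:rho}.
\end{lem}

\begin{proof}
By Proposition \ref{p:ap}, $f_n\le\Phi:=C(M+P+W)$, and $\rho[\Phi]\le C/t$. By Lemma \ref{l:bil},
\[
Q^+(\Phi,\Phi)+\nu[\Phi]\Phi\le Ct^{-1}W+C\sum_{k\ge k_0,\,\pm}\mu^{-2}\bigl(\mu^{-5}M_k+|\eta|^{-\alpha}\bigr)\1_{\Omega_j}\1_{|\eta|\le2\kappa}.
\]
We have $\log_+\Phi\le C(k+|\log|\eta||)$ on $S_j$, and $\log_+\Phi\le C$ off $S$. Recall that $dx\,dv=\mu^{12}dY\,d\eta$. It follows that $\Phi$ and the right hand side are integrable against $1+|x|^2+|v|^3+\log_+\Phi$, uniformly for $t\le T_0$. Also $\Phi(t)$ is bounded in $L^{3/2}$.

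A subsequence of $f_n$ thus converges weakly in $L^1$ to some $f\le\Phi$. We use the averaging lemma of \cite{GLPS} in the following form. If $f_n$ and $(\Dt)f_n$ are dominated by a fixed integrable function, then $\int f_n\phi(v)\,dv$ is relatively compact in $L^1_{\rm loc}$ for every $\phi\in C_c(\R^3)$.

Each collision term, paired with a test function, is the integral of $f_n(v)f_n(v_*)$ against a bounded continuous function of $(t,x,v,v_*)$. On compact sets we approximate that function by sums of products, and we control the rest by $\Phi$. This shows that the collision terms converge weakly to those of $f$. Moreover $f_n(t_n)\to f_0$ in $L^1$, as $F(t_n)\to f_0$ and $h_n(t_n)$ has mass $O(t_n^6)$. Passing to the limit in Duhamel's formula, we find that $f$ is a solution with initial value $f_0$. The moment bounds above give the local conservation laws.

To prove \eqref{eq:H}, let $\mathcal M=e^{-|x-tv|^2-|v|^2}$ and $f^\epsilon=f+\epsilon\mathcal M$. The function $\mathcal M$ solves the free transport equation, and $Q(\mathcal M,\mathcal M)=0$. On $[t',T]$, with $t'>0$, it is bounded by a multiple of $W$. The bounds above then justify
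\[
\frac d{dt}\int f^\epsilon\log f^\epsilon=\int Q(f,f)\log f^\epsilon=-\mathcal D(f^\epsilon)+O(\epsilon|\log\epsilon|).
\]
Letting $\epsilon\to0$ and using Fatou's lemma, we obtain the entropy inequality on $[t',t]$. Finally $f(t')\to f_0$ in $L^1$ as $t'\to0$, with bounded second moments and bounded $L^{3/2}$ norms. So the entropies converge.
\end{proof}

Taking $h_0=0$ we obtain, along a subsequence, a solution $f^0$ on $[0,T_0]$. Since $f_n=h_n$ off $S$,
\begin{equation}\label{eq:f0}
f^0\le t^NW\quad\text{off }S .
\end{equation}

\subsection{The seeded solutions}

Let $4^{-i}\le T_0$ and $n>i$. We solve \eqref{eq:sys} with $t_0=t_n$ and
\[ h_0(x,v)=\vartheta\,4^{-pn}\1_E(8^nx,2^nv),\qquad\vartheta\ge0. \]
Call $\vartheta$ good if the solution exists on $[t_n,4^{-i}]$ and $\|h(t)\|\le t^p$ there. By Proposition \ref{p:ap}, $0$ is good and the good values form a closed set. This set is bounded, uniformly in $i$ and $n$, because of the condition at $t=t_n$.

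Let $\vartheta_{i,n}$ be the largest good value, and $h_{i,n}$ the corresponding hot part. By continuous dependence, $\sup_tt^{-p}\|h_{i,n}(t)\|=1$. So there is $t_{i,n}\in[t_n,4^{-i}]$ with
\begin{equation}\label{eq:touch}
\|h_{i,n}(t_{i,n})\|\ge t_{i,n}^p/2 .
\end{equation}
Put $H^l_{i,n}=4^{pl}h_{i,n}\circ D_{2^{-l}}$. Then $\|H_{i,n}^l(t)\|\le t^p$. By \eqref{eq:h}, this function solves \eqref{eq:lin} up to an error of norm at most $C(2^{-l}t^{p-1/2}+4^{l(p-1-N)}t^N)$. So Lemma \ref{l:lim} applies whenever $l\to\infty$.

\begin{lem}\label{l:late}
There is $c_0>0$ such that $t_{i,n}\ge c_04^{-i}$ whenever $n-i\ge1/c_0$.
\end{lem}

\begin{proof}
Otherwise there is a sequence with $n-i\to\infty$ and $4^it_{i,n}\to0$. We may assume that $\vartheta_{i,n}\to\vartheta$.

First take $l=n$. A weak-$*$ limit of $H^n_{i,n}$ solves the limit equation for all $t\ge3/4$, has the initial value $\vartheta\1_E$, and is bounded by $t^pW$. Lemma \ref{l:grow} forces $\vartheta=0$. By \eqref{eq:vol}, $\|H^n_{i,n}(t)\|$ then tends to zero uniformly on bounded intervals. In view of \eqref{eq:touch}, $t_{i,n}/t_n\to\infty$.

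Now choose $l$ so that $4^lt_{i,n}\in(\frac14,1]$. The time intervals of $H^l_{i,n}$ exhaust $(0,\infty)$, so every weak-$*$ limit vanishes by Lemma \ref{l:p}. By Lemma \ref{l:lim}, $\|H^l_{i,n}(t)\|\to0$ uniformly on $[\frac14,1]$. This contradicts \eqref{eq:touch}.
\end{proof}

For each $i$ we let $n\to\infty$ along a subsequence. Lemma \ref{l:sol} gives an admissible solution $f^i$ on $[0,4^{-i}]$, with the initial value $f_0$ and the bound \eqref{eq:rho}. We will show that it differs from $f^0$ for all large $i$.

Suppose that $f^i=f^0$ on $[0,4^{-i}]$ for infinitely many $i$. Let $S_\infty$ be the union of the $S_j$ over all $k\in\Z$. It contains $S$ and is invariant under $D_2$. By \eqref{eq:f0}, as $n\to\infty$ the functions $H^i_{i,n}$ converge weak-$*$ off $S_\infty$ to a function bounded by $4^{i(p-N)}t^NW$. A diagonal choice gives $n_i\ge2i$ such that $H^i_{i,n_i}$ converges weak-$*$, along a subsequence, to a function $H$ on $0<t<1$ which vanishes off $S_\infty$.

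By Lemma \ref{l:lim}, $H$ solves \eqref{eq:lin} with $l=\infty$. By \eqref{eq:pyth}, $K_\infty H$ involves only the values of $H$ over the sets $\Omega_j$ with $|\eta|>\kappa$. Hence $K_\infty H=0$. Then \eqref{eq:W} gives $\|H(t)\|\le2^qt'^p$ for every $t'<t$, so $H=0$.

Using Lemma \ref{l:lim} once more, we find that $\|H^i_{i,n_i}(t)\|\to0$ uniformly on $[c_0,1]$. By Lemma \ref{l:late} this contradicts \eqref{eq:touch}, and Theorem \ref{t2} is proved. \qed

\section{Uniqueness below the threshold}

We finish with the proof of Theorem \ref{t3}. Let $\tilde f$ be another solution with the same initial value, and put $y(t)=\int(f-\tilde f)_+\,dx\,dv$. The two solutions have the same mass, so $\|f-\tilde f\|_{L^1}=2y$. Their collision terms are bounded in $L^1$, so $y(t)\le Ct$. On the set where $f>\tilde f$,
\[
Q(f,f)-Q(\tilde f,\tilde f)\le2Q^+\bigl(f,(f-\tilde f)_+\bigr)+\nu\bigl[|f-\tilde f|\bigr]f .
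\]
Integrating over that set, we get $y'\le4A(\epsilon/t+\gamma)y$. Hence $y(t)\le C(t/t')^{4A\epsilon}\,t'$ for $0<t'<t$. Letting $t'\to0$ gives $y=0$. \qed

\end{document}
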